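\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\F}{\mathbb F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\supp}{supp}

\title{The Probability of an Eigenvalue Outside the Support for Large Dimensional Noncentral Sample Covariance Matrices and Polynomials in Gaussian Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

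\begin{document}
\maketitle

\begin{abstract}
Let $B_n=\frac1n(R_n+T_n^{1/2}X_n)(R_n+T_n^{1/2}X_n)^*$, where $X_n$ is a $p\times n$ Gaussian matrix and $R_n$, $T_n$ are nonrandom, with no commutation assumed. An interval inside a gap of the limiting spectrum is known to be free of eigenvalues for large $n$. We find the exact exponential rate of the probability that it is not, which is also the rate at which exact separation fails. The rate is the smallest increase of an explicit potential between the solution of the limiting equations that defines the spectrum and another real solution comparable with it. We prove the same formula for a general class of Gaussian matrices with nonrandom matrix coefficients. In particular, the largest eigenvalue of every self-adjoint polynomial in independent GOE, GUE or Ginibre matrices satisfies a large deviation principle, whose rate is computed from a finite system of algebraic equations.
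\end{abstract}

\section{Introduction}

Let $\F=\mathbb R$ and $\beta=1$, or $\F=\mathbb C$ and $\beta=2$. Unless stated otherwise, matrices have entries in $\F$. We consider the information-plus-noise matrix
\[
B_n=\frac1n(R_n+T_n^{1/2}X_n)(R_n+T_n^{1/2}X_n)^*,
\]
with a nonrandom $p\times n$ signal $R_n$, a nonrandom noise covariance $T_n$, and a matrix $X_n$ of independent standardized entries. Put $y_n=p/n$. The spectrum of $B_n$ is described by the system
\begin{equation}\label{sys}
g=\frac1n\tr T_nK^{-1},\qquad h=-\frac{1-y_n}z+\frac1n\tr K^{-1},\qquad K=\frac{R_nR_n^*}{n(1+g)}-z(I+hT_n).
\end{equation}
It has one solution $(g_0(z),h_0(z))$ consisting of Stieltjes transforms \cite{HLN}. The distribution $\underline F_n$ with transform $h_0$ approximates the spectral distribution of the $n\times n$ companion of $B_n$.

Bai and Silverstein proved that no eigenvalues appear in the gaps of $\underline F_n$ when $R_n=0$ \cite{BS98} and when $T_n$ is scalar \cite{BS12}. For $R_n=0$ they also showed that the predicted number of eigenvalues lies on each side of a gap, which is called exact separation \cite{BS99}. Bai, Hu, Silverstein and Zhou \cite{BHSZ,BHSZ2} extended both statements to commuting $R_nR_n^*$ and $T_n$. More general correlations are treated in \cite{ZZXS}, and local laws and edge fluctuations in \cite{HHB}. The absence of outliers for polynomials in Gaussian matrices is the theorem of Haagerup and Thorbj\o rnsen \cite{HT}; see also \cite{Sch,AEKN}.

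These results say that counting the eigenvalues above a threshold placed in a gap eventually gives the right answer. In this paper we determine how unlikely an error is. For $x>0$ and real $g,h$, define
\[
D_x(g,h)=\begin{pmatrix}x(I+hT_n)&R_n/\sqrt n\\ R_n^*/\sqrt n&(1+g)I\end{pmatrix},\qquad
\Psi_x(g,h)=xgh+\frac1n\log|\det D_x(g,h)|.
\]
The critical points of $\Psi_x$ with $g\ne-1$ are the real solutions of \eqref{sys} at $z=x$. Let $x\notin\supp\underline F_n$. We call a critical point $(g,h)\neq(g_0,h_0)$ \emph{ordered} if $(g-g_0)(h-h_0)\ge0$ and $D_x(g,h)$ has as many negative eigenvalues as $D_x(g_0,h_0)$. Set
\begin{equation}\label{In}
I_n(x)=\frac\beta2\inf\big\{\Psi_x(g,h)-\Psi_x(g_0,h_0):\ (g,h)\text{ an ordered critical point}\big\}.
\end{equation}

\begin{theorem}\label{th1}
Assume that
\begin{enumerate}
\item[(a)] the entries of $X_n$ are independent standard Gaussian variables over $\F$;
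\item[(b)] $y_n\to y\in(0,\infty)$;
\item[(c)] $\|R_n\|/\sqrt n$, $\|T_n\|$ and $\|T_n^{-1}\|$ are bounded;
\item[(d)] $0<a'<a<b<b'$, and $(a',b')$ does not meet $\supp\underline F_n$ for all large $n$.
\end{enumerate}
Then $\inf_{[a,b]}I_n$ stays between two positive constants for large $n$, and
\begin{equation}\label{main}
\frac1n\log\P\big(B_n\text{ has an eigenvalue in }[a,b]\big)+\inf_{x\in[a,b]}I_n(x)\longrightarrow0 .
\end{equation}
Let $\lambda_1\ge\dots\ge\lambda_p$ be the eigenvalues, $\lambda_0=\infty$, $\lambda_{p+1}=0$, and let $k_n$ be the number of $i\in\{1,\dots,p\}$ with $\P(\lambda_i>b)>1/2$. Then \eqref{main} also holds for the probability that the exact separation $\{\lambda_{k_n}>b,\ \lambda_{k_n+1}<a\}$ fails.
\end{theorem}

The signal may have any rank, and $R_n$ and $T_n$ may have spikes. The interval may lie in an interior gap or beyond either end of the spectrum.

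The formula is an instance of a general principle. Let $X$ be an $m\times m$ standard Gaussian matrix over $\F$, and consider the $d\times d$ Hermitian matrix
\begin{equation}\label{model}
H=A+W,\qquad W=\frac1{\sqrt d}\sum_{k=1}^\ell\big(U_kXV_k^*+V_kX^*U_k^*\big).
\end{equation}
Here $\ell$ is fixed, $m=O(d)$, and $A=A^*$, $U_k$, $V_k$ are nonrandom with bounded norms. Disjoint blocks of $X$ are independent, so \eqref{model} allows any fixed number of independent Gaussian matrices. Write $\av B=d^{-1}\tr B$ and
\[
\cS(B)=\sum_{k,l}\big(\av{BV_lV_k^*}U_kU_l^*+\av{BU_lU_k^*}V_kV_l^*\big).
\]
For $z\in\mathbb C^+$ the Dyson equation
\begin{equation}\label{mde}
M^{-1}=A-z-\cS(M)
\end{equation}
has a unique complex solution $M(z)$ with $\Im M>0$, and $\av{M(z)}$ is the Stieltjes transform of a probability measure $\mu=\mu_d$. At a real $x\notin\supp\mu$ the matrix $M(x)$ is Hermitian. An \emph{ordered solution} at $x$ is a Hermitian solution $M'$ of \eqref{mde} over $\F$, with $z=x$, such that $M'-M(x)$ is nonzero and either positive or negative semidefinite. Define
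\begin{align*}
\Phi(M)&=\tfrac12\av{M\cS(M)}-\av{\log|M|},\\
I_\Lambda(x)&=\frac\beta2\inf\big\{\Phi(M')-\Phi(M(x)):\ M'\text{ ordered at }x,\ |\av{M'-M(x)}|\le\Lambda\big\},
\end{align*}
with $\inf\emptyset=\infty$. The closed $\delta$-neighbourhood of an interval $J$ is denoted by $J^\delta$.

\begin{theorem}\label{th2}
Let $J$ be a compact interval at distance at least $\kappa>0$ from $\supp\mu_d$ for all large $d$, and let $0<\delta<\kappa/4$.
\begin{enumerate}
\item[(i)] For every $\Gamma>0$ there is $\Lambda$ such that, for all large $d$,
\[
d^{-1}\log\P(\spec H\cap J\ne\emptyset)\le-\min\big\{\Gamma,\ \inf\nolimits_{J^\delta}I_\Lambda\big\}+\delta .
\]
\item[(ii)] Suppose that the family $(A,U_kU_l^*,V_kV_l^*)_{k,l}$ converges strongly. That is, the normalized trace and the norm of every polynomial in it converge to those of a family in a $C^*$-algebra with a faithful tracial state. Then for every $\Lambda$ and all large $d$,
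\[
d^{-1}\log\P(\spec H\cap J^\delta\ne\emptyset)\ge-\inf\nolimits_{J}I_\Lambda-\delta .
\]
\end{enumerate}
\end{theorem}

Because Theorem \ref{th2} covers interior gaps, it can be combined with linearization. Let $\mathfrak p$ be a self-adjoint $*$-polynomial with coefficients in $\F$. Let $\mathfrak p_N$ be its value at independent $N\times N$ Gaussian matrices $X_1,\dots,X_r$ with independent centred entries of variance $1/N$. This includes polynomials in GOE or GUE matrices. Let $\mathfrak p_\infty$ be its value at free circular elements. By \cite{And,BMS} there is a self-adjoint $L\times L$ pencil over $\F$,
\begin{equation}\label{lin}
a_0+\sum_j(b_jX_j+b_j^*X_j^*)=\begin{pmatrix}0&u\\u^*&q\end{pmatrix},\qquad \mathfrak p=-uq^{-1}u^*,
\end{equation}
in which $q$ has a polynomial inverse. Put $\eta(m)=\sum_j(b_jmb_j^*+b_j^*mb_j)$. For $x\notin\spec\mathfrak p_\infty$ and small real $s$, consider the $L\times L$ equation
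\[
m^{-1}=a_0-xe_{11}-s-\eta(m).
\]
Let $m$ be the solution obtained as a limit from $\Im s>0$, let $m'$ range over the ordered solutions, and set
\begin{equation}\label{Ipoly}
\mathcal I(x)=\frac\beta2\,\lim_{\delta\downarrow0}\ \inf_{|s|\le\delta}\ \inf_{m'}\Big\{\frac12\tr\big(m'\eta(m')-m\eta(m)\big)-\log\Big|\frac{\det m'}{\det m}\Big|\Big\}.
\end{equation}

\begin{theorem}\label{th3}
For every real $x\notin\spec\mathfrak p_\infty$,
\begin{equation}\label{local}
\lim_{\delta\downarrow0}\limsup_{N\to\infty}\frac1N\log\P\big(\operatorname{dist}(x,\spec\mathfrak p_N)\le\delta\big)=-\mathcal I(x),
\end{equation}
and the same holds with $\liminf$. Let $x_+=\max\spec\mathfrak p_\infty$. The largest eigenvalue of $\mathfrak p_N$ satisfies a large deviation principle at speed $N$, with a good rate function equal to $\infty$ for $x<x_+$, to $0$ at $x_+$, and to $\mathcal I(x)$ for $x>x_+$.
\end{theorem}

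\begin{remark}
Let $A$ have eigenvalues $\pm1$ in equal numbers, and let $W$ be $\sqrt t$ times a GOE matrix, with $t<1$. At the centre $x=0$ of the gap, $M=A^{-1}$ and the ordered solutions are $(A\pm\sqrt{1-t})^{-1}$. The rate there is $\frac14(t^{-1}-1+\log t)$.
\end{remark}

\begin{remark}
Large deviations of the largest eigenvalue were obtained for the GOE in \cite{BDG} and for its rank one deformations in \cite{Mai}. The method of tilting by spherical integrals \cite{GH} covers deformed Wigner matrices \cite{McK}, centred sample covariance matrices \cite{Mal,HM}, variance profiles \cite{DGH} and linear Gaussian pencils \cite{GHR}. In the scalar case, the role of a second branch of the Stieltjes transform appears in \cite{Mal,HM}. Spherical integrals see only the ends of the spectrum, whereas the largest eigenvalue of a polynomial corresponds in general to an interior gap of \eqref{lin}. Interior gaps have been treated for invariant ensembles \cite{BG}, where the joint eigenvalue density is explicit. For Haar unitary matrices, Austin \cite{Aus} proved a large deviation principle for strong convergence, with a rate expressed as an entropy of representations. To our knowledge, Theorems \ref{th1}--\ref{th3} are new. We treat Gaussian entries only; already for Wigner matrices the rate depends on the entry distribution \cite{AGH}.
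\end{remark}

The proof starts from the Kac--Rice formula for eigenpairs, in the spirit of \cite{EKS}, and estimates the determinant in it as in \cite{BBM}. This leads to a nonconvex minimization over the covariance of the eigenvector. The main new step, Theorem \ref{thalg}, shows that every minimizer is proportional to $M'-M$ for an ordered solution $M'$.

Section 2 sets up the variational problem. Section 3 reduces the random part to it, and Section 4 solves it. The three theorems are deduced in Section 5, and Section 6 collects the standard tools.

\section{Preliminary Results}

From now on, $K$ and $c$ denote positive constants independent of $d$. Let $\widetilde W$ be the matrix $W$ of \eqref{model} built from a complex Gaussian $X$. Then $\cS(B)=\E\,\widetilde WB\widetilde W$. Hence $\cS$ is completely positive and $\av{B\cS(B')}=\av{\cS(B)B'}$. Its range has bounded dimension, and $\|\cS(B)\|\le K\av{|B|}$. For $w,y\in\F^d$,
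\begin{equation}\label{cov}
\beta d\operatorname{Var}(\Re\,y^*Ww)=\Re\,y^*\cC_wy,\qquad \cC_wy:=\cS(d\,ww^*)y+\cS(d\,wy^*)w .
\end{equation}
Indeed, $\E|y^*\widetilde Ww|^2=y^*\cS(ww^*)y$ and $\E(y^*\widetilde Ww)^2=y^*\cS(wy^*)w$. In the real case, $W$ has the law of $\sqrt2$ times the entrywise real part of $\widetilde W$.

\begin{lemma}\label{lemM}
Let $x\notin\supp\mu$ and $M=M(x)$. The positive map $B\mapsto M\cS(B)M$ has spectral radius less than one, and $\Phi(M)=\int\log|\lambda-x|\,\mu(d\lambda)$.
\end{lemma}
\begin{proof}
Differentiating \eqref{mde} gives $\dot M=M^2+M\cS(\dot M)M$. At $x$ we have $\dot M>0$ by Lemma \ref{toolM}, and $M^2>0$. This proves the first claim. By the same identity, the derivative of $\frac12\av{M\cS(M)}-d^{-1}\log\det M$ in $z\in\mathbb C^+$ is $-\av M$. Comparing real parts at infinity proves the second claim.
\end{proof}

The covariance \eqref{cov} may be degenerate, so we regularize. Let $G$ be an independent GOE or GUE matrix with limiting spectrum $[-2,2]$, and put $H_\ep=H+\sqrt\ep\,G$. This is again of the form \eqref{model}, with $\cS_\ep(B)=\cS(B)+\ep\av BI$. We write $M_\ep,\mu_\ep,\Phi_\ep$ for the associated objects. For fixed $\delta$ and small $\ep$,
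\begin{equation}\label{approx}
\P(\|H_\ep-H\|>\delta/2)\le e^{-cd\delta^2/\ep}.
\end{equation}
By Lemma \ref{toolM}, $\supp\mu_\ep$ lies within $2\sqrt\ep$ of $\supp\mu$. We always take $x\in J^{\kappa/2}$ and $\ep$ so small that $x$ is at distance at least $\kappa/4$ from $\supp\mu_\ep$. Uniqueness in \eqref{mde} and the definition of $\Phi$ give
\begin{equation}\label{sub}
M_\ep(x)=M\big(x+\ep\av{M_\ep(x)}\big),\qquad \Phi_\ep(B)=\Phi(B)+\tfrac\ep2\av B^2 .
\end{equation}

\begin{lemma}\label{transfer}
Let $x\in J^{\kappa/4}$. The constants below do not depend on $\ep$.
\begin{enumerate}
\item[(a)] Let $M'$ be an ordered solution for $\cS$ at $x$ with $|\av{M'-M(x)}|\le\Lambda$. If $\ep$ is small in terms of $\Lambda$, then $M'$ is an ordered solution for $\cS_\ep$ at $x_\ep=x-\ep\av{M'}$, and
\[
\Phi_\ep(M')-\Phi_\ep(M_\ep(x_\ep))\le\Phi(M')-\Phi(M(x))+K_\Lambda\ep .
\]
\item[(b)] Let $M'$ be an ordered solution for $\cS_\ep$ at $x$, and $\theta=\av{M'-M_\ep(x)}$. If $\ep(1+|\theta|)$ is small, then $M'$ is an ordered solution for $\cS$ at $x''=x+\ep\av{M'}$, and
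\[
\Phi(M')-\Phi(M(x''))\le\Phi_\ep(M')-\Phi_\ep(M_\ep(x))+K\ep(1+|\theta|).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases $M'$ plainly solves the stated equation. The inequalities follow from \eqref{sub}, because $x\mapsto\Phi(M(x))$ is Lipschitz by Lemma \ref{lemM}. It remains to check the order. We treat positive differences; negative ones are symmetric.

(a) By \eqref{sub}, $M_\ep(x_\ep)=M(x')$ for a point $x'$ with
\[
x-x'=\ep\av{M'-M(x)}+\ep\av{M(x)-M(x')}.
\]
The last term is at most $K\ep|x-x'|$ in modulus, so $x>x'$. Hence $M'\ge M(x)>M(x')$.

(b) Now $M_\ep(x)=M(x')$ with $x''-x'=\ep\theta>0$. For $t\in[x',x'']$ the matrix $N_t=M'-M(t)$ satisfies
\[
N_t=M'\big(\cS(N_t)+x''-t\big)M(t).
\]
So for $t<x''$, $N_t\ge0$ implies that $N_t$ is invertible. Since $N_{x'}\ge0$, continuity gives $N_t>0$ on $[x',x'')$, and thus $N_{x''}\ge0$. If $N_{x''}=0$, then $\theta=\av{M(x'')-M(x')}\le K\ep\theta$, which is impossible for small $\ep$.
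\end{proof}

\emph{In the rest of this section and in Sections 3 and 4, $\ep>0$ is fixed and is dropped from the notation.} Thus $B\mapsto\cS(B)-\ep\av BI$ is completely positive, and constants may depend on $\ep$. We write $M=M(x)$.

For $Q>0$ and any matrix $P$, let
\begin{gather*}
q_Q(P)=\av{\cS(Q)PQ^{-1}P^*}+\Re\av{P\cS(P)},\qquad b_Q(P)=2\Re\av{(A-x)P}-q_Q(P),\\
\cJ_x(Q)=\av{\log\cS(Q)}-\av{\log Q}-1+\max_Pb_Q(P).
\end{gather*}
Expanding the square shows that
\begin{equation}\label{square}
q_Q(P)=\tfrac12\E\av{Z_P^2},\qquad Z_P=Q^{-1/2}\big(P^*\widetilde WQ+Q\widetilde WP\big)Q^{-1/2}=Z_P^* .
\end{equation}
The function $\cJ_x$ is invariant under scaling of $Q$, and we normalize $\av Q=1$ when convenient. In the complex case $b_Q$ is unchanged when a real multiple of $iQ$ is added to $P$, so we maximize over $P$ with $\av P$ real. For such $P$, keeping only the contribution of $G$ in \eqref{square} gives
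\begin{equation}\label{coercive}
q_Q(P)\ge\ep\big(\av{PQ^{-1}P^*}+\av P^2\big).
\end{equation}
Hence the maximizer $P$ is unique and smooth in $Q$, the maximum equals $q_Q(P)$, and $\av{|P|}^2\le\av{PQ^{-1}P^*}\le K$. The maximizer is characterized by
\begin{equation}\label{statP}
A-x=\cS(Q)PQ^{-1}+\cS(P^*).
\end{equation}
The term $-\av{\log Q}$ forces $\cJ_x$ to attain its minimum on $\{Q>0,\av Q=1\}$.

\begin{lemma}\label{value}
Let $M'=M+\theta Q$ be an ordered solution, with $\av Q=1$, and let $\Sigma=\cS(Q)$. Then $Q=M'\Sigma M>0$, the maximizer of $b_Q$ is $P=M+\theta Q/2$, and $\cJ_x(Q)=\Phi(M)+\Phi(M')$.
\end{lemma}
\begin{proof}
Subtracting the two equations gives $M^{-1}-M'^{-1}=\theta\Sigma$. So $Q=M'\Sigma M$ is invertible, and $\Sigma MQ^{-1}=M^{-1}-\theta\Sigma$. This gives \eqref{statP}, and also $PQ^{-1}P=\Sigma^{-1}+\theta^2Q/4$. Therefore
\[
q_Q(P)=1+\tfrac{\theta^2}4\av{Q\Sigma}+\av{P\cS(P)}=1+\tfrac12\av{M\cS(M)}+\tfrac12\av{M'\cS(M')}.
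\]
Finally, $\av{\log\Sigma}-\av{\log Q}=-\av{\log|M|}-\av{\log|M'|}$.
\end{proof}

\section{Estimation of the Random Part}

Let $\rho(x)\,dx$ be the expected number of eigenvalues of $H$ in $dx$. For any interval $J'$,
\begin{equation}\label{first}
\frac1d\int_{J'}\rho\le\P(\spec H\cap J'\neq\emptyset)\le\int_{J'}\rho ,
\end{equation}
so it suffices to find the exponential order of $\rho$.

For a unit vector $w$, let $E_w=\{z\in\F^d:w^*z\in\mathbb R\}$, a real Euclidean space. By \eqref{cov}, $Hw$ is Gaussian in $E_w$ with mean $Aw$ and covariance $\cC_w/(\beta d)$, and $\ep\le\cC_w\le K$ on $E_w$. With $z=(A-x)w$, define
\[
\Xi_x(w)=\av{\log\cS(d\,ww^*)}-1+\Re\,z^*\cC_w^{-1}z .
\]
Let $\pi$ be the uniform probability measure on the unit sphere of $\F^d$.

\begin{lemma}\label{KR}
Uniformly in $x\in J^{\kappa/2}$,
\[
\rho(x)=e^{\beta d\,\Phi(M)+o(d)}\int e^{-\beta d\,\Xi_x(w)/2}\,\pi(dw).
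\]
\end{lemma}
\begin{proof}
Write a matrix with eigenpair $(x,w)$ as $xww^*+H_\perp$, where $H_\perp$ acts on $w^\perp$. A variation $\dot w\perp w$ changes the component of $Hw$ in $w^\perp$ by $(x-H_\perp)\dot w$. The change of variables formula therefore gives
\[
\rho(x)=v_d\int f_w(xw)\,\E\big[|\det(H_\perp-x)|^\beta\,\big|\,Hw=xw\big]\,\pi(dw).
\]
Here $f_w$ is the density of $Hw$ on $E_w$, and $v_d$ is the volume of the projective space. By Stirling's formula, the product of $v_d$ and the normalizing constant of a Gaussian density with covariance $I/(\beta d)$ on $E_w$ is $e^{\beta d/2+o(d)}$. The operator $\cC_w$ differs from $\cS(d\,ww^*)$ by a bounded rank. By interlacing, $\log\det_{E_w}\cC_w=\beta d\av{\log\cS(d\,ww^*)}+O(1)$. Hence
\[
v_df_w(xw)=e^{-\beta d\,\Xi_x(w)/2+o(d)}.
\]

It remains to show that the conditional expectation is $e^{\beta d\Phi(M)+o(d)}$, uniformly in $w$ and $x$. The conditioned $X$ has the law of $X-\mathcal L((H-x)w)$, where $\mathcal L(\zeta)=\E[X\mid Ww=\zeta]$. By Gaussian regression, $\mathcal L(\zeta)$ is a constant multiple of
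\[
\sqrt d\sum_kU_k^*(yw^*+wy^*)V_k,\qquad y=\cC_w^{-1}\zeta .
\]
So conditioning changes $H$ by a matrix of bounded rank and of norm at most $K(1+\|H\|)$.

Let $\varphi(\lambda)=\log\max(|\lambda-x|,\tau)$, with $\tau<\kappa/4$. In this coupling, interlacing gives
\[
|\tr\varphi(H_\perp)-\tr\varphi(H)|\le K_\tau\log(2+\|H\|).
\]
The variable $\tr\varphi(H)$ is a $K_\tau$-Lipschitz function of $X$. Its mean is $d\Phi(M)+o(d)$ by Lemmas \ref{lemM} and \ref{toolglobal}, and $\|H\|$ has bounded moments. Since $\log|\det(H_\perp-x)|\le\tr\varphi(H_\perp)$, Gaussian concentration and the Cauchy--Schwarz inequality give the upper bound.

For the lower bound, the compression of $G$ to $w^\perp$ is independent of $Gw$ and of the remaining noise. So Lemma \ref{toolwegner} applies to the conditioned $H_\perp$, and
\[
\E\big[\tr\varphi(H_\perp)-\log|\det(H_\perp-x)|\big]=\int_0^\tau\E\,\#\{i:|\lambda_i(H_\perp)-x|<r\}\,\frac{dr}r\le Kd\tau .
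\]
Apply Jensen's inequality, and let $\tau\downarrow0$ after $d\to\infty$.
\end{proof}

\begin{lemma}\label{upper}
Uniformly in $x\in J^{\kappa/2}$, $\ d^{-1}\log\rho(x)\le\beta\Phi(M)-\frac\beta2\min\cJ_x+o(1)$.
\end{lemma}
\begin{proof}
Let $\mathcal D=\{Q\ge0:\av Q=1\}$. For $Q\in\mathcal D$ and a matrix $Y$, put
\[
\mathcal E(Q,Y)=\av{\log\cS(Q)}-1+2\Re\av{(A-x)YQ}-\av{\cS(Q)YQY^*}-\Re\av{YQ\,\cS(YQ)}.
\]
Taking $y=Yw$ in $\Re\,z^*\cC_w^{-1}z\ge2\Re\,y^*z-\Re\,y^*\cC_wy$ gives $\Xi_x(w)\ge\mathcal E(d\,ww^*,Y)$. For $Q>0$ with maximizer $P$, let $Y_Q=PQ^{-1}$. Then $\mathcal E(Q,Y_Q)=\cJ_x(Q)+\av{\log Q}$.

By \eqref{statP}, $Y_Q=\cS(Q)^{-1}(A-x-\cS(P^*))$. The matrices $\cS(Q)\ge\ep$ and $\cS(P^*)$ are bounded elements of a space of bounded dimension. So for each accuracy, the family $\{Y_Q\}$ has a net in operator norm whose size does not depend on $d$. The function $\mathcal E$ is Lipschitz in bounded $Y$, uniformly on $\mathcal D$. For fixed $Y$ it is a Lipschitz function of boundedly many quantities $\av{BQ}$ with $\|B\|\le K$. Given $\alpha>0$, we can therefore cover $\mathcal D$ by $K_\alpha$ compact convex cells, on each of which every function $\mathcal E(\cdot,Y_{Q})$ varies by at most $\alpha$.

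Fix a cell, and let $\mathcal W$ be the set of unit vectors $w$ with $d\,ww^*$ in it. If the cell contains no invertible matrix, then $\mathcal W$ lies in a proper subspace and $\pi(\mathcal W)=0$. Otherwise let $Q$ maximize $\av{\log Q}$ on the cell. The first order condition gives $w^*Q^{-1}w\le1$ on $\mathcal W$. Thus the cone $\{rw:0\le r\le1,\ w\in\mathcal W\}$ lies in an ellipsoid, and $\pi(\mathcal W)\le(\det Q)^{\beta/2}$. On $\mathcal W$ we also have $\Xi_x\ge\cJ_x(Q)+\av{\log Q}-\alpha$. So the cell contributes at most $e^{-\beta d(\cJ_x(Q)-\alpha)/2}$ to the integral in Lemma \ref{KR}.
\end{proof}

For the lower bound we need many vectors whose quadratic statistics are those of a given $Q$. The very large eigenvalues of $Q$ require separate treatment.

\begin{lemma}\label{lower}
For each $d$, let $M'=M+\theta Q$ be an ordered solution at $x=x_d\in J^{\kappa/3}$, with $\av Q=1$ and $\theta$ bounded. Put $Q_1=(Q-\sqrt d)_+$. Suppose that there are bounded vectors $v\in\F^d$ with
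\begin{equation}\label{real}
|M'^{-1}v|\to0,\qquad\|\cS(d\,vv^*-Q_1)\|\to0,\qquad|v|^2-\av{Q_1}\to0 .
\end{equation}
Then $d^{-1}\log\rho(x')\ge-\frac\beta2(\Phi(M')-\Phi(M))-o(1)$, uniformly for $|x'-x|\le1/d$.
\end{lemma}
\begin{proof}
Both $\Xi_x$ and $\Phi(M(x))$ are Lipschitz in $x$, so we may take $x'=x$. In the notation of Lemma \ref{value},
\[
Y:=PQ^{-1}=\frac\theta2+\Sigma^{-1}M'^{-1}
\]
is bounded. Since $M'^{-1}=\Sigma MQ^{-1}$,
\begin{equation}\label{kernel}
|M'^{-1}u|\le Kd^{-1/2}|u|\qquad\text{for $u$ in the range of }Q_1 .
\end{equation}
Thus, up to $o(1)$, the matrix $Y$ acts as the scalar $\theta/2$ both on $v$ and on the range of $Q_1$.

Let $Q_0=Q-Q_1$ and $w=v+d^{-1/2}Q_0^{1/2}\xi$, where $\xi$ is standard Gaussian in $\F^d$. For bounded $B$, the variable $w^*Bw$ has mean $\av{B(Q_0+d\,vv^*)}$ and variance $O(d^{-1/2})$. Put $y=Yw$. By \eqref{real}, \eqref{kernel} and the symmetry of $\cS$, the following hold with probability at least $1/2$:
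\begin{gather*}
|w|=1+o(1),\qquad|\xi|^2=d+o(d),\qquad y^*\Sigma y=\av{\Sigma PQ^{-1}P}+o(1),\\
\|\cS(d\,ww^*)-\Sigma\|=o(1),\qquad\|\cS(d\,wy^*)-\cS(P)\|=o(1).
\end{gather*}
On this event \eqref{statP} gives $\cC_wy=(A-x)w+o(1)$, and $\Re\,y^*\cC_wy=q_Q(P)+o(1)$. Hence
\[
\Xi_x(w/|w|)=\cJ_x(Q)+\av{\log Q}+o(1).
\]
On the same event, the density of $w$ is at most $(\det Q_0)^{-\beta/2}e^{o(d)}$ divided by the volume of the unit ball. These vectors $w$ lie in a ball of radius $1+o(1)$, so their directions fill a set of $\pi$-measure at least $(\det Q_0)^{\beta/2}e^{-o(d)}$. Finally, $0\le\av{\log Q}-\av{\log Q_0}\le d^{-1/2}$. Lemmas \ref{KR} and \ref{value} finish the proof.
\end{proof}

\section{Evaluation of the Nonrandom Part}

The bounds of Lemmas \ref{upper} and \ref{lower} match because of the following theorem.

\begin{theorem}\label{thalg}
Let $Q$ be a minimizer of $\cJ_x$ with $\av Q=1$. There is a real $\theta\ne0$ such that $M+\theta Q$ solves \eqref{mde} at $x$. Consequently,
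\[
\min\cJ_x=\Phi(M)+\min\{\Phi(M'):M'\text{ an ordered solution at }x\}.
\]
\end{theorem}

Stationarity alone does not imply this. We show that any other stationary point has an explicit direction of descent at second order.

\begin{proof}
We may take $x=0$. Let $P$ be the maximizer of $b_Q$, and set
\[
\Sigma=\cS(Q),\qquad\Pi=P-M,\qquad\Omega=PQ^{-1}P^*-\Sigma^{-1}.
\]
We use $2\times2$ block matrices. The map $\cS$ and multiplication by $M$ act on each block, and $\av\cdot$ still means $d^{-1}\tr$. We write $e_{ij}$ for the block matrix units and $\sigma=e_{12}+e_{21}$.

\medskip\noindent\emph{Step 1. A doubled Dyson equation.}
For a general invertible Hermitian block matrix, define
\[
\cF\begin{pmatrix}Q&P^*\\P&\Omega\end{pmatrix}=-\frac1d\log\Big|\det\begin{pmatrix}Q&P^*\\P&\Omega\end{pmatrix}\Big|+2\Re\av{AP}-\av{Q\cS(\Omega)}-\Re\av{P\cS(P)}-2 .
\]
If $Q>0$ and $\Omega':=PQ^{-1}P^*-\Omega>0$, this equals
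\begin{equation}\label{split}
\av{\log\cS(Q)}-\av{\log Q}-1+b_Q(P)+\Big[\av{\cS(Q)\Omega'}-\av{\log\cS(Q)}-\av{\log\Omega'}-1\Big].
\end{equation}
The bracket is nonnegative and vanishes when $\Omega'=\cS(Q)^{-1}$. Our $P$ maximizes $b_Q$ and our $Q$ minimizes $\cJ_0$. So the block matrix $\bM$ formed from our $Q,P,\Omega$ is a critical point of $\cF$, and $\cF(\bM)=\cJ_0(Q)$.

Write $\bM=\sigma M+\bN$, so that $\bN=\left(\begin{smallmatrix}Q&\Pi^*\\\Pi&\Omega\end{smallmatrix}\right)$. Since $A=M^{-1}+\cS(M)$, the gradient of $\cF$ at any point $\sigma M+\bN$ is
\begin{equation}\label{grad}
\nabla\cF=\sigma M^{-1}-\bM^{-1}-\sigma\cS(\bN)\sigma=\sigma\big[M^{-1}\bN-\cS(\bN)(M+\sigma\bN)\big]\bM^{-1}.
\end{equation}
At our critical point, therefore,
\begin{equation}\label{ric}
M^{-1}\bN=\cS(\bN)(M+\sigma\bN).
\end{equation}
We shall also use \eqref{ric} in the two equivalent forms
\begin{equation}\label{ric2}
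\bN\bM^{-1}=M\cS(\bN)\sigma,\qquad\bN\sigma\cS(\bN)=\bN M^{-1}-M\cS(\bN).
\end{equation}

\medskip\noindent\emph{Step 2. Two Schur complements.}
Set
\[
C=\Pi Q^{-1}\Pi^*,\qquad D=\cS(\Pi)\Sigma^{-1}\cS(\Pi^*),\qquad E=\Omega-C,\qquad\Delta=\cS(C)-D .
\]
The block matrix $\left(\begin{smallmatrix}Q&\Pi^*\\\Pi&C\end{smallmatrix}\right)$ is positive semidefinite, and $\Delta$ is the Schur complement of its image under $\cS$. The map $\cS-\ep\av\cdot I$ is completely positive, Schur complements are monotone, and $\av\Pi$ is real. Hence
\begin{equation}\label{gamma}
\Delta\ge\gamma I,\qquad\gamma=\ep\big(\av C-\av\Pi^2\big)=\ep\big\langle(\Pi-\av\Pi Q)Q^{-1}(\Pi-\av\Pi Q)^*\big\rangle\ge0 .
\end{equation}
Multiply \eqref{ric} on the left by the block row $(-\cS(\Pi)\Sigma^{-1},\ I)$, and on the right by the block column with entries $-Q^{-1}\Pi^*$ and $I$. The row maps $\cS(\bN)$ to $(0,\ \cS(\Omega)-D)$, and $\bN$ maps the column to the one with entries $0$ and $E$. We obtain
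\begin{equation}\label{Eeq}
E=M\big(\cS(\Omega)-D\big)M=M\cS(E)M+M\Delta M .
\end{equation}
By Lemma \ref{lemM}, $E$ is the sum of the iterates of the positive map $B\mapsto M\cS(B)M$ applied to $M\Delta M$. So $E\ge M\Delta M$, and
\begin{equation}\label{pos}
\av{E\Delta}\ge\gamma^2\av{M^2}.
\end{equation}

\medskip\noindent\emph{Step 3. The variation.}
For small real $t$, let
\[
\bN_t=(I+te_{12})\bN(I+te_{21})=\begin{pmatrix}Q_t&\Pi_t^*\\\Pi_t&\Omega\end{pmatrix},\qquad\bM_t=\sigma M+\bN_t .
\]
Thus $Q_t=Q+t(\Pi+\Pi^*)+t^2\Omega$ and $\Pi_t=\Pi+t\Omega$. Put $P_t=M+\Pi_t$. We claim that
\begin{equation}\label{descent}
\cJ_0(Q_t)\le\cJ_0(Q)-2t^2\av{E\Delta}+O(|t|^3).
\end{equation}
Equation \eqref{ric} transforms into
\begin{equation}\label{rict}
M^{-1}\bN_t=\cS(\bN_t)\big(M+(\sigma-2te_{22})\bN_t\big).
\end{equation}
By \eqref{grad} and the first identity in \eqref{ric2},
\begin{equation}\label{gradt}
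\nabla\cF(\bM_t)=-2t\,\sigma\cS(\bN)e_{22}M\cS(\bN)\sigma+O(t^2).
\end{equation}
We now compute three contributions to $\cJ_0(Q_t)$.

First, pair \eqref{gradt} with $\dot\bM_t=e_{12}\bN+\bN e_{21}+O(t)$. Using $\sigma e_{12}=e_{22}$, we get
\[
\frac d{dt}\cF(\bM_t)=-4t\,\Re\big\langle e_{22}M\cS(\bN)e_{22}\,\bN\sigma\cS(\bN)\big\rangle+O(t^2).
\]
The second identity in \eqref{ric2} then gives
\begin{equation}\label{c1}
\cF(\bM_t)=\cJ_0(Q)+2t^2\Big[\av{(M\cS(\Omega))^2}-\av{\Omega\cS(\Omega)}\Big]+O(|t|^3).
\end{equation}

Second, the $(2,2)$ block of $\nabla\cF(\bM_t)$ is $\Omega_t'^{-1}-\cS(Q_t)$. By \eqref{gradt} it equals $-2t\,\cS(\Pi^*)M\cS(\Pi)+O(t^2)$. So the bracket in \eqref{split}, evaluated at $\bM_t$, is
\begin{equation}\label{c2}
2t^2\big\langle\big(\Sigma^{-1}\cS(\Pi^*)M\cS(\Pi)\big)^2\big\rangle+O(|t|^3)=2t^2\av{(MD)^2}+O(|t|^3).
\end{equation}

Third, the $(1,1)$ block of \eqref{rict} says that
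\[
A-\cS(Q_t)P_tQ_t^{-1}-\cS(P_t^*)=-2t\,\cS(\Pi_t^*)\Pi_tQ_t^{-1}.
\]
Let $Z=Q_t^{-1/2}\Pi_t^*\widetilde W\Pi_tQ_t^{-1/2}$, and define $Z_Y$ by \eqref{square} with $Q_t$ in place of $Q$. For every $Y$,
\begin{align}
b_{Q_t}(P_t+Y)-b_{Q_t}(P_t)&=-4t\,\Re\av{Y^*\cS(\Pi_t^*)\Pi_tQ_t^{-1}}-q_{Q_t}(Y)\notag\\
&=\E\big\langle-2tZ_YZ-\tfrac12Z_Y^2\big\rangle\le2t^2\,\E\av{Z^2}=2t^2\av{C\cS(C)}+O(|t|^3).\label{c3}
\end{align}

By \eqref{split}, $\cJ_0(Q_t)$ is at most \eqref{c1} minus \eqref{c2} plus the right side of \eqref{c3}. By \eqref{Eeq} and the symmetry of $\cS$,
\begin{align*}
\av{(M\cS(\Omega))^2}-\av{(MD)^2}&=\av{E(\cS(\Omega)+D)},\\
\av{\Omega\cS(\Omega)}-\av{C\cS(C)}&=\av{E(\cS(\Omega)+\cS(C))}.
\end{align*}
The difference of the right sides is $-\av{E\Delta}$. This proves \eqref{descent}.

\medskip\noindent\emph{Step 4. Conclusion.}
Since $Q$ is a minimizer, \eqref{descent} and \eqref{pos} force $\gamma=0$. By \eqref{gamma}, $\Pi=\theta Q/2$ with $\theta$ real. The $(1,1)$ block of \eqref{ric} becomes
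\[
(M^{-1}-\theta\Sigma)Q=\Sigma M .
\]
If $\theta=0$, then $Q=M\cS(Q)M$, contrary to Lemma \ref{lemM}. The display also gives $(M^{-1}-\theta\Sigma)(M+\theta Q)=I$, which is \eqref{mde} for $M+\theta Q$. The formula for the minimum follows from Lemma \ref{value}.
\end{proof}

\section{Completing the proof}

We restore $\ep$ in the notation and put
\[
I^\ep(x)=\frac\beta2\min\cJ_x-\beta\Phi_\ep(M_\ep(x)).
\]
By Theorem \ref{thalg}, this is the minimum of $\frac\beta2(\Phi_\ep(M')-\Phi_\ep(M_\ep(x)))$ over the ordered solutions for $\cS_\ep$ at $x$.

\begin{proof}[Proof of Theorem \ref{th2}]
(i) Take $\ep$ so small that \eqref{approx} is at most $e^{-\Gamma d}$. By \eqref{first} and Lemma \ref{upper},
\[
d^{-1}\log\P(\spec H\cap J\neq\emptyset)\le-\min\big\{\Gamma,\ \inf\nolimits_{J^{\delta/2}}I^\ep\big\}+o(1).
\]
Suppose that $I^\ep(x)\le\Gamma$, with the minimum attained at $M'=M_\ep(x)+\theta Q$. We have $\av{\log Q}\le0$ and $\cS_\ep(Q)\ge\ep$. So \eqref{coercive} and Lemma \ref{value} give
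\[
\log\ep-1+\ep\big(\av{M_\ep(x)}+\theta/2\big)^2\le\cJ_x(Q)\le2\Gamma+K,
\]
with $K$ independent of $\ep$. Thus $\theta$ is bounded in terms of $\ep$ and $\Gamma$, and $\ep|\theta|\to0$ as $\ep\to0$, uniformly in $d$. For small $\ep$ and a suitable $\Lambda$, Lemma \ref{transfer}(b) now gives
\begin{equation}\label{back}
I^\ep(x)\le\Gamma\ \Longrightarrow\ I_\Lambda(x'')\le I^\ep(x)+\delta/2\quad\text{for some $x''$ with }|x''-x|\le\delta/2 .
\end{equation}
This proves (i).

(ii) It suffices to treat an arbitrary sequence of points $x\in J$ and ordered solutions $M'$ with $|\av{M'-M(x)}|\le\Lambda$, and we may pass to subsequences. The matrices $M'^{-1}$ are bounded, so $\Phi(M')-\Phi(M(x))\le K_\Lambda$. By Lemma \ref{transfer}(a), $M'$ is an ordered solution for $\cS_\ep$ at $x_\ep$. Once \eqref{real} is verified, Lemma \ref{lower} and \eqref{first} give the lower bound for $H_\ep$, and \eqref{approx} transfers it to $H$ for small $\ep$.

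Let $\mathcal A$ be the unital $C^*$-algebra generated by the limiting family, with trace $\tau$. By convergence of norms, along a subsequence the functionals $B\mapsto\av{BQ_1}$ converge on polynomials to a positive functional $\phi$ on $\mathcal A$. The functionals $\tau(f\,\cdot)$ with $f\ge0$ form a convex cone. Since $\tau$ is faithful, a self-adjoint element on which all of them are nonnegative is positive. By the Hahn--Banach theorem, $\phi$ is therefore a weak$^*$ limit of functionals $\tau(ff^*\,\cdot)$ with $f$ a polynomial.

Evaluate $f$ at the given matrices, and set $v=d^{-1/2}(ff^*)^{1/2}\xi$ with $\xi$ standard Gaussian. In the real case, use the entrywise real part of $ff^*$. By Chebyshev's inequality and a diagonal argument, there are nonrandom vectors $v$ with $v^*Bv-\av{BQ_1}\to0$ for every monomial $B$ of degree at most two in the family. This gives the last two conditions in \eqref{real}. The matrix $M'^{-1}$ is a combination of $I$ and the family with bounded coefficients. Hence
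\[
|M'^{-1}v|^2=\av{M'^{-2}Q_1}+o(1),
\]
which tends to zero by \eqref{kernel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $Y=n^{-1/2}(R_n+T_n^{1/2}X_n)$, $H=\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$, $d=p+n$ and $J=[\sqrt a,\sqrt b]$. This is of the form \eqref{model}, with
\[
\cS(B)=n^{-1}\operatorname{diag}\big((\tr B_{22})T_n,\ \tr(T_nB_{11})I\big).
\]

\emph{The ordered solutions.} A solution of \eqref{mde} at $s=\sqrt x$ has the form
\begin{equation}\label{form}
M^{-1}=\begin{pmatrix}-s(I+hT_n)&R_n/\sqrt n\\R_n^*/\sqrt n&-s(1+g)I\end{pmatrix},\qquad sg=\frac1n\tr T_nM_{11},\quad sh=\frac1n\tr M_{22}.
\end{equation}
This matrix is congruent to $-D_x(g,h)$, and the two scalar equations say that $(g,h)$ is critical for $\Psi_x$. Moreover, $d\,\Phi(M)-n\Psi_x(g,h)$ depends only on $x$, $p$ and $n$. Comparing the traces of the diagonal blocks of $M^{-1}M=MM^{-1}=I$ gives
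\begin{equation}\label{chiral}
s(\tr M_{22}-\tr M_{11})=p-n .
\end{equation}
For complex $s$, the same computation turns \eqref{mde} into \eqref{sys}. So $M(s)$ corresponds to $(g_0,h_0)$, and by (d) the interval $J$ stays away from $\supp\mu$.

If $M'\ge M$, then $g\ge g_0$ and $h\ge h_0$, so $M'^{-1}\le M^{-1}$. Together these two matrix inequalities force equal inertia. Conversely, suppose that $M'^{-1}\le M^{-1}$ with equal inertia. Then the segment between them consists of invertible matrices, and so $M'\ge M$. The opposite sign is symmetric. Thus ordered solutions correspond exactly to ordered critical points.

Let $N=M'-M\ge0$. By \eqref{chiral}, $\tr N_{11}=\tr N_{22}$, so $\cS(N)\ge c\av NI$. If $\av N$ were large, $M'=(M^{-1}-\cS(N))^{-1}$ would have norm at most one, which would bound $\av N$. The same applies when $N\le0$. Hence
\begin{equation}\label{apriori}
|\av{M'-M}|\le K\qquad\text{for every ordered solution at }s\in J^{\kappa/2}.
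\end{equation}
So for $\Lambda\ge K$ we have $I_\Lambda(s)=I(s):=(n/d)I_n(s^2)$.

\emph{The lower bound.} We verify \eqref{real} without strong convergence. The matrix $\cS(d\,vv^*)$ depends only on the two quadratic forms $v_1^*T_nv_1$ and $|v_2|^2$. By Lemma \ref{tooldines}, some $v$ in the range of $Q_1$ satisfies $\cS(d\,vv^*)=\cS(Q_1)$. For $u$ in this range, pair $M'^{-1}u$ with $(u_1,-u_2)$. Then \eqref{form} and \eqref{kernel} give
\[
|u_1|^2=(1+g)|u_2|^2-h\,u_1^*T_nu_1+O(d^{-1/2})|u|^2 .
\]
Apply this to $v$ and to the eigenvectors of $Q_1$. It shows that $v$ is bounded and that $|v|^2-\av{Q_1}\to0$. So \eqref{real} holds for $\cS_\ep$, and the conclusion of Theorem \ref{th2}(ii) is valid here.

\emph{Removing $\delta$.} Let $s$ be the midpoint of $J$. With probability at least $e^{-Kd}$, the first row and the first column of $Y$ are both within a small fixed distance of $s$ times the first coordinate vector. On this event $H$ has an eigenvalue in $J$. So for a large fixed $\Gamma$, the two parts of Theorem \ref{th2} give
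\begin{equation}\label{sandwich}
\inf_{J^\delta}I-\delta\le-\frac1d\log\P(\spec H\cap J\neq\emptyset)\le\min\Big\{K,\ \inf_{J_\delta}I+\delta\Big\},
\end{equation}
where $J_\delta$ is $J$ shortened by $\delta$ at each end.

The function $I^\ep$ is locally Lipschitz, being locally a minimum of smooth functions over a compact set. Since $\partial_x\cJ_x=-2\av P$, its derivative, where it exists, equals $-\beta\theta/2$ for a minimizer. Where $I^\ep\le\Gamma$, the proof of \eqref{back} and \eqref{apriori} give $|\theta|\le K$, with $K$ independent of $\ep$. Thus $\min(I^\ep,\Gamma)$ is $K$-Lipschitz.

Start from a point where $\inf_{J^\delta}I$ is nearly attained. Pass to $I^\ep$ by Lemma \ref{transfer}(a), move into $J_{2\delta}$, and return by \eqref{back}. This shows that
\[
\inf_{J_\delta}I\le\inf_{J^\delta}I+K\delta .
\]
Together with \eqref{sandwich}, it proves \eqref{main} and the boundedness of $\inf_{[a,b]}I_n$.

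\emph{Positivity.} Fix $n$. Replace $(R_n,T_n)$ by $(\sqrt k\,R_n\otimes I_k,\ T_n\otimes I_k)$, take complex noise, and let $k\to\infty$. This does not change $\Psi_x$. By Lemma \ref{toolHT}, the distance from $\spec H$ to $J$ has median at least $\kappa/2$ for large $k$. It is a $K(nk)^{-1/2}$-Lipschitz function of the noise, so it vanishes with probability at most $e^{-cnk}$, with $c$ independent of $n$. Now \eqref{main}, applied to this sequence, gives $\inf_{[a,b]}I_n\ge\beta c/2$.

\emph{Exact separation.} Separation fails exactly when there is an eigenvalue in $[a,b]$, or $\lambda_{k_n}<a$, or $\lambda_{k_n+1}>b$. Each of the last two events has probability at most $1/2$. Changing $X_n$ by one in Frobenius norm moves the singular values of $Y$ by $O(n^{-1/2})$. By Lemma \ref{tooliso}, for large $n$,
\[
\P(\lambda_{k_n}<a)\le2\P(\lambda_{k_n}\in[a,b]),\qquad\P(\lambda_{k_n+1}>b)\le2\P(\lambda_{k_n+1}\in[a,b]).
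\]
So the probability of failure is between one and five times the probability in \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $H$ be the pencil \eqref{lin} minus $xe_{11}$, evaluated at $X_1,\dots,X_r$, so that $d=LN$. It is of the form \eqref{model}, and its coefficients are fixed matrices tensored with $I_N$. They converge strongly, and every solution of \eqref{mde} has the form $m'\otimes I_N$.

The Schur factorization reads
\[
H=\Theta^*\operatorname{diag}(\mathfrak p_N-x,\ q)\,\Theta,
\]
where $\Theta^{\pm1}$ and $q^{\pm1}$ are polynomials. The same factorization for circular elements shows that $0\notin\supp\mu$. Theorem \ref{th2} therefore proves \eqref{local}, and its $\liminf$ version, with $\operatorname{dist}(0,\spec H)$ in place of $\operatorname{dist}(x,\spec\mathfrak p_N)$. Let $\mathcal B_t=\{\max_j\|X_j\|\le t\}$. On $\mathcal B_t$, the two distances are comparable whenever one of them is small, with constants depending on $t$. Also $\P(\mathcal B_t^c)\le e^{-ct^2N}$ for large $t$. Letting $\delta\to0$ and then $t\to\infty$ proves \eqref{local}.

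The largest eigenvalue $\lambda_1$ is exponentially tight, so it suffices to find its local rates. At $x_+$ the rate is zero, because $\lambda_1\to x_+$ in probability by Lemma \ref{toolHT}.

For $x<x_+$, take a bounded Lipschitz $f\ge0$ that vanishes on $(-\infty,(x+x_+)/2]$ and is positive at $x_+$. Then $N^{-1}\tr f(\mathfrak p_N)$ tends to a positive limit. On $\mathcal B_t$ it is a $K_t/N$-Lipschitz function of the standardized entries. By concentration, the local rate at $x$ is infinite.

For $x>x_+$, the upper bound follows from \eqref{local}. For the lower bound, apply Lemma \ref{tooliso} to the event $\{\lambda_1\ge x-\delta\}\cap\mathcal B_t$. For small $\delta$ and large $N$, its probability is at most $1/2$ and its unit neighbourhood lies in $\{\lambda_1>x-2\delta\}$. Hence
\[
\P(x-2\delta<\lambda_1<x-\delta)\ge\tfrac12\P(\lambda_1\ge x-\delta)-2\P(\mathcal B_t^c).
\]
The event $\{\lambda_1\ge x-\delta\}$ contains the event in \eqref{local}, and $t$ is arbitrary. This completes the proof.
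\end{proof}

\section{Mathematical tools}

\begin{lemma}[\cite{HRS,HT}]\label{toolM}
For $z\in\mathbb C^+$, equation \eqref{mde} has exactly one solution with positive imaginary part. Write $\widetilde W=\sum_j\xi_jA_j$ with independent standard real Gaussian $\xi_j$, and let $s_j$ be free semicircular elements with trace $\tau$. Then
\[
M(z)=(\mathrm{id}\otimes\tau)\Big(A\otimes1+\sum_jA_j\otimes s_j-z\Big)^{-1},
\]
and $\supp\mu$ is the spectrum of $A\otimes1+\sum_jA_j\otimes s_j$. In particular, if $x$ is at distance at least $\kappa$ from $\supp\mu$, then $\|M(x)\|\le\kappa^{-1}$ and $0<\dot M(x)\le\kappa^{-2}$. In the real case $M(x)$ is real, by uniqueness.
\end{lemma}

\begin{lemma}\label{toolglobal}
In the model \eqref{model}, $\E\av{\varphi(H)}-\int\varphi\,d\mu_d\to0$, uniformly over $1$-Lipschitz functions $\varphi$.
\end{lemma}
\begin{proof}
This is the standard global law. Let $\bar G=\E(H-z)^{-1}$. For real $X$, the matrix $\E WBW$ differs from $\cS(B)$ by $O(\|B\|/d)$ in norm. Gaussian integration by parts and the Poincar\'e inequality thus give $(A-z-\cS(\bar G))\bar G=I+O(1/d)$ for fixed $z\in\mathbb C^+$. For large $\Im z$, the equation is a contraction on a small ball, so $\|\bar G-M(z)\|\to0$. The claim follows because Stieltjes transforms determine weak limits, the supports of $\mu_d$ are bounded, and $\|H\|$ has bounded moments.
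\end{proof}

\begin{lemma}[\cite{APSSS}]\label{toolwegner}
Let $G$ be a $d\times d$ GOE or GUE matrix with limiting spectrum $[-2,2]$, and let $B$ be nonrandom and Hermitian over the same field. The expected number of eigenvalues of $B+G$ in an interval of length $r$ is at most $Kdr$, with $K$ absolute.
\end{lemma}

\begin{lemma}[\cite{Din}]\label{tooldines}
The image of a finite dimensional real vector space under a pair of real quadratic forms is a convex cone in $\mathbb R^2$.
\end{lemma}

\begin{lemma}[Gaussian isoperimetry \cite{Led}]\label{tooliso}
If a set has standard Gaussian measure at most $1/2$, its Euclidean unit neighbourhood has at least $3/2$ times its measure. A $1$-Lipschitz function exceeds its mean, or its median, by $t$ with probability at most $e^{-t^2/2}$.
\end{lemma}

\begin{lemma}[\cite{HT,Sch}]\label{toolHT}
Consider a fixed self-adjoint $*$-polynomial with matrix coefficients in independent real, or independent complex, $N\times N$ Gaussian matrices with independent centred entries of variance $1/N$. Almost surely, its spectral distribution and its spectrum converge to those of the same polynomial in free circular elements.
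\end{lemma}

\end{document}
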